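\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sgn}{\mathop{\rm sgn}}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Susceptibility functions of analytic unimodal maps\\ and natural boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We prove a natural boundary theorem of Szeg\H{o} type for Ruelle's susceptibility function of a real analytic unimodal map with negative Schwarzian derivative. Suppose that the critical orbit is infinite and has a Lyapunov exponent $\chi>0$. Then the circle $|z|=e^{-\chi/2}$ is a natural boundary, for every perturbation which is not identically zero on the postcritical orbit and every observable outside countably many hyperplanes. This applies to almost every non-regular map of the quadratic family. For these maps the linear response series therefore cannot, in general, be summed by analytic continuation to $z=1$.

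\section{Introduction}

Let $I=[-1,1]$, and let $f:I\to I$ be a real analytic map with $f(\pm1)=-1$ and $f'(-1)>1$. We assume that $0$ is the only critical point of $f$, that $f''(0)<0$, and that the Schwarzian derivative of $f$ is negative away from $0$. The basic example is the quadratic family
\begin{equation}\label{eq:quad}
f_a(x)=a-1-ax^2,\qquad 1/2<a\le 2 .
\end{equation}
We use the notation
\[
c_k=f^k(0),\qquad D_k=(f^{k-1})'(c_1)\qquad (k\ge1).
\]

Suppose that $f$ has an absolutely continuous invariant probability measure $\mu=\rho\,dx$. Given $X,\varphi\in C^1(I)$, called the \emph{perturbation} and the \emph{observable}, one defines the \emph{susceptibility function}
\begin{equation}\label{eq:Psi}
\Psi_{X,\varphi}(z)=\sum_{m\ge0}\kappa_m z^m,\qquad
\kappa_m=\int_I X\cdot(\varphi\circ f^m)'\,d\mu .
\end{equation}
Formally, $\Psi_{X,\varphi}(1)$ is the derivative of $\int\varphi\,d\mu$ at $t=0$ when $f$ is replaced by $f+tX\circ f$. For uniformly hyperbolic attractors the analogous series converges at $z=1$ and does give the derivative \cite{R1}. In the presence of a critical point its coefficients may grow exponentially.

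Ruelle proposed to give a meaning to $\Psi_{X,\varphi}(1)$ by analytic continuation. For Markovian maps, where the critical orbit is finite, and analytic data, Ruelle \cite{R2} and Jiang and Ruelle \cite{JR} showed that the series continues meromorphically and is regular at $z=1$. The problem is to decide what happens when the critical orbit is infinite.

For Misiurewicz maps, Ruelle \cite{R3} described $\rho$ as a regular part plus inverse square root ``spikes'' at the points $c_k$, and discussed their effect on the susceptibility. Baladi and Smania \cite{BS} obtained a spike decomposition for slowly recurrent maps. For \emph{piecewise expanding} unimodal maps with a dense critical orbit, Baladi, Marmi and Sauzin \cite{BMS} proved, under non-degeneracy conditions on the data, that the unit circle is a natural boundary. They used the theory of right limits of bounded sequences \cite{Ag}, \cite{BrS}, which extends Szeg\H{o}'s theorem on power series with finitely many distinct coefficients. To our knowledge, the case of smooth maps has remained open; see \cite{BMS} and the survey \cite{B}. In that case the coefficients carry the weights $|D_m|^{1/2}$, whose fluctuations need not be bounded even after the exponential growth is removed.

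Throughout the paper we make the following assumption:
\begin{equation}\label{eq:H}
\text{the orbit of $0$ is infinite, and }\ \chi=\lim_{k\to\infty}\frac{\log|D_k|}{k}\ \text{ exists and is positive.}
\end{equation}
A parameter in (\ref{eq:quad}) is called \emph{regular} if $f_a$ has a hyperbolic attracting cycle. The non-regular parameters form a set of positive Lebesgue measure \cite{J}. Avila and Moreira \cite{AM1}, \cite{AM2} proved that, for almost every non-regular parameter, the measure $\mu$ exists, the critical orbit is equidistributed with respect to $\mu$, and the limit in (\ref{eq:H}) exists and equals the Lyapunov exponent of $\mu$, which is positive. Thus (\ref{eq:H}) holds for almost every non-regular parameter.

Put $R=e^{-\chi/2}<1$. We show that $\Psi_{X,\varphi}$ is always holomorphic for $|z|<R$. If $X(c_k)\ne0$ for some $k$, then the circle $|z|=R$ is its natural boundary for all $\varphi$ outside a countable union of closed hyperplanes in $C^1(I)$ (Theorem \ref{th:main}). In particular, this holds for generic smooth or analytic observables, and for $\varphi(x)=e^{\xi x}$ with all but countably many $\xi$ (Corollary \ref{co:generic}). Ruelle's problem is thereby answered in the negative for almost every non-regular quadratic map (Corollary \ref{co:quad}). The hyperplanes are not explicit, so the theorem does not decide the case of a single prescribed observable, such as $\varphi(x)=x$. Nor do we treat Collet--Eckmann maps for which the limit in (\ref{eq:H}) fails to exist.

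Section \ref{sec:radii} contains distortion estimates. In Section \ref{sec:density} we write $\rho$ as a sum of \emph{monotone} spikes and deduce a formula for $\kappa_m$. This is a variant of the density estimate of Nowicki \cite{N} and of the decompositions in \cite{R3}, \cite{BS}. In Section \ref{sec:limits} we rescale the iterates of $f$ near $c_1$, in the manner of Zalcman \cite{Z}, at times when a weighted majorant of $\kappa_m$ is nearly maximal. We show that these times can be chosen so that the limiting orbit is not periodic. In Section \ref{sec:main} we compute the corresponding right limit of $(\kappa_m)$. Continuation across an arc forces a linear relation among its terms, and non-periodicity shows that this relation cannot hold for all $\varphi$. The weights are constructed in the Appendix.

We shall use two standard facts about unimodal maps with negative Schwarzian derivative; see \cite{MS}. By Singer's theorem and (\ref{eq:H}), all cycles of $f$ are repelling. Hence, first, every open interval has an iterate containing $0$ in its interior (there are no wandering intervals, by Guckenheimer's theorem). Second, there is at most one absolutely continuous invariant probability measure (Lebesgue measure is ergodic, by the theorem of Blokh and Lyubich).

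We write $B(x,r)$ for a closed disc in $\CC$, and $\|\cdot\|$ for the supremum norm on $I$. The letters $c,C$ denote positive constants, which may change from line to line.

\section{Distortion estimates along the critical orbit and the radii $r_m$.}
\label{sec:radii}

Since $D_{k+1}=f'(c_k)D_k$ and $|f'(x)|\asymp|x|$ on $I$, assumption (\ref{eq:H}) gives
\begin{equation}\label{eq:slow}
\log|c_k|=o(k).
\end{equation}
The points $0,c_1,c_2,\dots$ are distinct and lie in the interior of $I$.

Fix $\eta_0\in(0,1)$ such that $f$ is holomorphic near the closed $\eta_0$-neighborhood of $I$ in $\CC$. For $m\ge0$, let $r_m$ be the largest $r$ such that, for each $i=0,\dots,m$, the iterate $f^i$ is defined on $B(c_1,r)$ and maps it into $B(c_{i+1},\eta_0)$. The sequence $r_m$ is non-increasing. By maximality,
\begin{equation}\label{eq:max}
f^i(B(c_1,r_m))\ \text{ meets the boundary of }\ B(c_{i+1},\eta_0)\ \text{ for some } i\le m .
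\end{equation}
The Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
|f^m(c_1+z)-c_{m+1}|\le\eta_0|z|/r_m\quad(|z|\le r_m),\qquad |D_{m+1}|\le\eta_0/r_m .
\end{equation}

\begin{lemma}\label{lem:dist}
Let $0<\epsilon<\chi$, and put $\delta_k=\delta e^{-(\chi+\epsilon)k}$, where $\delta=\delta(\epsilon)>0$ is sufficiently small. Then:
\begin{list}{}{}
\item (1) For $1\le i\le k$ and $|z|\le\delta_k$, we have $f^{i-1}(c_1+z)\in B(c_i,\eta_0)$ and
\[
|(f^{i-1})'(c_1+z)-D_i|\le|D_i|/2 .
\]
\item (2) $\log r_m=-\chi m+o(m)$.
\item (3) For $m\ge0$, $k\ge1$ and $x\in I$, we have
\[
|f^m(x)-c_{m+k}|\le C_\epsilon\,\frac{e^{2\epsilon k}}{|D_k|\,r_{m+k-1}}\,|x-c_k| .
\]
\end{list}
\end{lemma}

\begin{proof}
By (\ref{eq:H}) and (\ref{eq:slow}), we have $\delta_k\sum_{l\le k}|D_l|/|c_l|\le C_\epsilon\delta$. We prove (1) by induction on $i$. If it holds up to $i<k$, then $|f^{l-1}(c_1+z)-c_l|\le\frac32|D_l|\delta_k$ for $l\le i$. Hence
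\[
\frac{(f^{i})'(c_1+z)}{D_{i+1}}=\prod_{l\le i}\frac{f'(f^{l-1}(c_1+z))}{f'(c_l)}
=\prod_{l\le i}\Big(1+O\Big(\frac{|D_l|\delta_k}{|c_l|}\Big)\Big)=1+O_\epsilon(\delta).
\]
For small $\delta$ this gives the derivative bound for $i+1$, and the inclusion follows by integration.

By (1) and (\ref{eq:schwarz}), we have $\delta_{m+1}\le r_m\le\eta_0/|D_{m+1}|$. Since $\epsilon$ is arbitrary, (2) follows.

To prove (3), let $r=\min(\delta_k,r_{m+k-1})$. By (2), $r_{m+k-1}\le Ce^{-(\chi-\epsilon)k}$, so that $r\ge ce^{-2\epsilon k}r_{m+k-1}$. By (1) and Rouch\'e's theorem, $f^{k-1}(B(c_1,r))$ contains $B(c_k,|D_k|r/2)$. Therefore $f^m$ maps the latter disc into $B(c_{m+k},\eta_0)$. For $x$ in this disc, (3) follows from the Schwarz lemma. For the remaining $x\in I$ it holds because its left side is at most $2$.
\end{proof}

\section{Decomposition of the density $\rho$ into monotone spikes and a formula for the coefficients $\kappa_m$.}
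\label{sec:density}

We call a function $g:\RR\to[0,\infty)$ a \emph{spike} if it vanishes for $t\le0$ and is non-increasing for $t>0$. Put $A_k=e^{-2\chi k/5}$. The image of the measure $dx/2$ on $I$ under $f^n$ has density
\[
\rho_n(x)=\tfrac12\sum_{f^n(y)=x}|(f^n)'(y)|^{-1}.
\]

\begin{lemma}\label{lem:finite}
For $x\in(-1,1)$ different from all the $c_k$, we have
\[
\rho_n(x)=e_n(x)+\sum_{k=1}^n\sum_{s=\pm1}g_{n,k,s}(s(x-c_k)),
\]
where $e_n\ge0$ tends to $0$ uniformly, and the $g_{n,k,s}$ are spikes with the following properties:
\begin{list}{}{}
\item (1) $g_{n,k,s}(t)=0$ if $c_k+st\notin I$.
\item (2) $g_{n,k,s}(t)\le CA_kt^{-1/2}$ for $t>0$, with $C$ independent of $n,k,s$.
\end{list}
\end{lemma}

\begin{proof}
Let $U$ be a lap of $f^n$, that is, a maximal open subinterval of $(-1,1)$ on which $(f^n)'\ne0$. It contributes to $\rho_n$ the function $g_U=\frac12|((f^n|_U)^{-1})'|$ on $f^n(U)$. The inverse branch has non-negative Schwarzian derivative, so $g_U^{-1/2}$ is concave.

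Cut $f^n(U)$ at a point of its closure where $g_U^{-1/2}$ is largest. This gives $g_U=g_{U,v}+g_{U,v'}$, where $v,v'$ are the endpoints of $U$, and $g_{U,v}$ is supported on one side of $f^n(v)$ and is non-increasing in the distance from $f^n(v)$. The terms with $v=\pm1$ are at most $|(f^n)'(\pm1)|^{-1}$, and we let $e_n$ be their sum.

Any other endpoint $v$ satisfies $f^j(v)=0$ for exactly one $j<n$. Put $k=n-j$, so that $f^n(v)=c_k$. Let $V$ be the lap of $f^j$ containing $v$; it also contains $U$. We claim that
\begin{equation}\label{eq:lap}
g_{U,v}(x)\le CA_k\,g_V(0)\,|x-c_k|^{-1/2}.
\end{equation}

The interval $f^j(U)$ has $0$ as an endpoint; let $\ell$ be its length. Since $g_V^{-1/2}$ is concave and positive, $g_V(y)\le4g_V(0)$ for $y\in f^j(U)$ with $|y|\le\ell/2$. Choose $\ell_k=c\sqrt{\delta_k}$ so that $|f(y)-c_1|\le\delta_k$ for $|y|\le\ell_k$. For such $y$, Lemma \ref{lem:dist}(1) gives
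\[
|f^k(y)-c_k|\le C|D_k|y^2,\qquad |(f^k)'(y)|\ge c|D_k||y| .
\]
Put $\ell'=\frac12\min(\ell,\ell_k)$. If $x=f^k(y)$ with $y\in f^j(U)$ and $|y|\le\ell'$, then
\[
g_U(x)=\frac{g_V(y)}{|(f^k)'(y)|}\le\frac{Cg_V(0)}{|D_k||y|}\le\frac{Cg_V(0)}{|D_k|^{1/2}|x-c_k|^{1/2}} .
\]
At the other points $x$ of $f^n(U)$, monotonicity gives $g_{U,v}(x)\le Cg_V(0)/(|D_k|\ell')$. At these points $|x-c_k|\le C|D_k|\ell'^2$ if $\ell\le\ell_k$, and $|x-c_k|\le2\le C\ell'^2/\delta_k$ otherwise. In all cases,
\[
g_{U,v}(x)\,|x-c_k|^{1/2}\le Cg_V(0)\max\big(|D_k|^{-1/2},\,|D_k|^{-1}\delta_k^{-1/2}\big).
\]
Taking $\epsilon$ small in the definition of $\delta_k$, we obtain (\ref{eq:lap}).

Now collect the terms with given $k$ and given side $s$ into $g_{n,k,s}$. Then (1) is clear. Each $v$ is an endpoint of two laps, and the sum of the numbers $g_V(0)$ is $\rho_{n-k}(0)$. Hence
\[
g_{n,k,s}(t)\le CA_k\,\rho_{n-k}(0)\,t^{-1/2}.
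\]

It remains to show that $\rho_n(0)$ is bounded. A spike whose integral is at most $1$ is at most $1/t$. Therefore, for any $k_0$,
\[
\rho_n(0)\le C+\sum_{k\le k_0}|c_k|^{-1}+\Big(C\sum_{k>k_0}A_k|c_k|^{-1/2}\Big)\max_{j<n}\rho_j(0).
\]
By (\ref{eq:slow}), the expression in parentheses is less than $1/2$ when $k_0$ is large. The bound follows by induction on $n$.
\end{proof}

Let $s_k=-\sgn D_k$.

\begin{proposition}\label{prop:density}
The measure $\mu$ exists, and its density is
\[
\rho(x)=\sum_{k\ge1}\sum_{s=\pm1}g_{k,s}(s(x-c_k)),
\]
where the $g_{k,s}$ are spikes with the following properties:
\begin{list}{}{}
\item (1) $g_{k,s}(t)\le CA_kt^{-1/2}$, and $g_{k,s}(t)=0$ if $c_k+st\notin I$.
\item (2) There is a constant $\gamma>0$ such that, as $t\downarrow0$, the product $t^{1/2}g_{k,s}(t)$ tends to $\gamma|D_k|^{-1/2}$ if $s=s_k$, and to $0$ otherwise.
\end{list}
\end{proposition}

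\begin{proof}
Take Ces\`aro means in Lemma \ref{lem:finite} and apply Helly's selection theorem. Along a subsequence, all the averaged spikes converge pointwise. By dominated convergence, the means of the $\rho_n$ converge in $L^1$ along this subsequence. The limit is an invariant probability density of the stated form, and (1) holds.

The term with indices $k,s$ gives mass at most $CA_k\sqrt t$ to any interval of length $t$. It gives mass $O(t)$ to intervals of length $t$ shrinking to a point other than $c_k$. By dominated convergence, as $t\downarrow 0$,
\begin{equation}\label{eq:mass}
\mu(y+s[0,t])=
\begin{cases}
\int_0^tg_{k,s}(\tau)\,d\tau+o(\sqrt t)&\text{if } y=c_k,\\
o(\sqrt t)&\text{if } y\notin\{c_1,c_2,\dots\}.
\end{cases}
\end{equation}

The same term gives mass at most $CA_k|c_k|^{-1/2}t$ to $[-t,t]$, as one sees by treating $t\le|c_k|/2$ and $t>|c_k|/2$ separately. This mass, divided by $t$, has a limit as $t\downarrow0$, because a monotone function has one-sided limits. By (\ref{eq:slow}), it follows that $\mu([-t,t])/t$ has a finite limit.

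This limit is positive. Indeed, some spike is non-zero, so $\rho\ge c$ on an open interval. An iterate of this interval contains a neighborhood of $0$. Since $\mu$ is invariant and $f'$ is bounded, $\rho$ is essentially bounded below by a positive constant on that neighborhood.

As $f''(0)<0$, invariance now gives $\mu([c_1-t,c_1])\sim2\gamma\sqrt t$ for some $\gamma>0$, while $\mu([c_1,1])=0$. For $k\ge1$, the point $c_{k+1}$ has two preimages, both non-critical. One is $c_k$. The other is not among the $c_l$, because these points are distinct. Hence invariance, (\ref{eq:mass}) and induction on $k$ show that $t^{-1/2}\mu(c_k+s[0,t])$ tends to $2\gamma|D_k|^{-1/2}$ if $s=s_k$, and to $0$ otherwise.

By (\ref{eq:mass}), the same is true of $t^{-1/2}\int_0^tg_{k,s}$. The value $g_{k,s}(t)$ lies between the means of $g_{k,s}$ over $[t,\lambda t]$ and over $[t/\lambda,t]$, for any $\lambda>1$. Letting $t\downarrow0$ and then $\lambda\downarrow1$, we obtain (2).
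\end{proof}

We may take $g_{k,s}$ to be right continuous on $(0,\infty)$. Let $\nu_{k,s}$ be the positive measure on $(0,\infty)$ with $\nu_{k,s}((t,\infty))=g_{k,s}(t)$, and put
\[
Q_{m,k,s}(\varphi)=\int\big(\varphi(f^m(c_k+st))-\varphi(c_{m+k})\big)\,d\nu_{k,s}(t),\qquad
[\varphi]=\|\varphi\|^{1/2}\|\varphi'\|^{1/2}.
\]

\begin{proposition}\label{prop:coeff}
For $X,\varphi\in C^1(I)$ we have:
\begin{list}{}{}
\item (1) $|Q_{m,k,s}(\varphi)|\le Ce^{-3\chi k/4}\,r_{m+k-1}^{-1/2}\,[\varphi]$.
\item (2) $\big|\kappa_m-\sum_{k,s}sX(c_k)Q_{m,k,s}(\varphi)\big|\le2\|X'\|\,\|\varphi\|$.
\item (3) The series (\ref{eq:Psi}) converges for $|z|<R$.
\end{list}
\end{proposition}

\begin{proof}
If $G$ is Lipschitz and $G(0)=0$, then Fubini's theorem gives
\begin{equation}\label{eq:fubini}
\int G\,d\nu_{k,s}=\int_0^\infty G'(t)\,g_{k,s}(t)\,dt .
\end{equation}
In particular, $\int\min(u,vt)\,d\nu_{k,s}(t)\le CA_k\sqrt{uv}$ for $u,v>0$. Together with Lemma \ref{lem:dist}(3) for a small $\epsilon$, this proves (1).

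To prove (2), put $\phi=\varphi\circ f^m$ and $G(t)=\int_0^t(X\phi')(c_k+s\tau)\,d\tau$. By Proposition \ref{prop:density} and (\ref{eq:fubini}), $\kappa_m$ is the sum over $k,s$ of $\int G\,d\nu_{k,s}$. Integration by parts gives
\[
\big|G(t)-sX(c_k)\big(\phi(c_k+st)-\phi(c_k)\big)\big|\le2t\,\|X'\|\,\|\varphi\| .
\]
Since $\sum_{k,s}\int t\,d\nu_{k,s}=\int\rho=1$, claim (2) follows. Claim (3) follows from (1), (2) and Lemma \ref{lem:dist}(2).
\end{proof}

\section{Rescaling limits of the iterates $f^n$ along peak sequences.}
\label{sec:limits}

Put
\[
a_m=R^m r_m^{-1/2}.
\]
By Lemma \ref{lem:dist}(2), $\log a_m=o(m)$. Let $\omega_N$ be the monotone weights attached to this sequence in the Appendix, and let $M_N=\sup_m\omega_N(m)a_m$. A \emph{peak sequence} is a sequence $n=n_N$, indexed by an infinite set of integers $N$, such that $\omega_N(n)a_n\ge cM_N$ with $c>0$ independent of $N$. Peak sequences clearly exist, and they tend to infinity by Proposition \ref{prop:A}(2).

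Along a peak sequence we have $r_n/r_m\le Ce^{\chi(m-n)}(\omega_N(n)/\omega_N(m))^2$ for $m\ge1$. By Proposition \ref{prop:A}(2), it follows that
\begin{equation}\label{eq:fixed}
\limsup_{N\to\infty}\ r_n/r_{n+j}\le Ce^{\chi j}\qquad(j\in\ZZ),
\end{equation}
with $C$ independent of $j$. Moreover, for all large $N$,
\begin{equation}\label{eq:back}
r_n/r_{n-i}\le Ce^{-2\chi i/3}\qquad(0\le i\le n).
\end{equation}
For $i\le n/2$ this follows in the same way, and for $i>n/2$ it follows from Lemma \ref{lem:dist}(2).

\begin{lemma}\label{lem:limits}
Every peak sequence has a subsequence along which the limits
\[
P_j(\tau)=\lim_{N\to\infty}f^{n+j}(c_1+r_n\tau)\qquad(j\in\ZZ)
\]
exist locally uniformly in $\tau\in\RR$. The functions $P_j:\RR\to I$ are real analytic and have the following properties:
\begin{list}{}{}
\item (1) $P_{j+1}=f\circ P_j$.
\item (2) $|P_j(\tau)-P_j(0)|\le Ce^{\chi j}|\tau|$.
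\item (3) $P_j'(0)\ne0$ for all sufficiently negative $j$.
\end{list}
\end{lemma}

\begin{proof}
By (\ref{eq:fixed}), for large $N$ the functions $f^{n+j}(c_1+r_nz)$ are holomorphic and uniformly bounded on the disc $|z|<ce^{-\chi j}$. By Montel's theorem and a diagonal argument, we may assume that they converge locally uniformly there for every $j$. These discs exhaust $\CC$ as $j\to-\infty$. Composing with iterates of $f$, we obtain convergence on $\RR$, analyticity, and (1). Claim (2) follows from Lemma \ref{lem:dist}(3) with $k=1$, and (\ref{eq:fixed}).

To prove (3), let $B=B(c_1,r_n)$, and let $i_0$ be a large integer independent of $N$. By (\ref{eq:schwarz}) and (\ref{eq:back}),
\begin{equation}\label{eq:diam}
{\rm diam}\,f^{n-i}(B)\le Ce^{-2\chi i/3}\le\eta_0/2\qquad(i_0\le i\le n).
\end{equation}
Suppose that $0\in f^{n-i}(B)$ for some such $i$. Since $f'(0)=0$, we get
\[
f^{n-i+1}(B)\subset B(c_1,Ce^{-4\chi i/3})\subset B(c_1,r_{i-1}/4),
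\]
where the second inclusion holds for large $i_0$ by Lemma \ref{lem:dist}(2). By (\ref{eq:schwarz}), the sets $f^{n-i+1}(B),\dots,f^n(B)$ then have diameter at most $\eta_0/2$. Together with (\ref{eq:diam}), this contradicts (\ref{eq:max}).

Hence $f^{n-i_0}$ has no critical point in $B$. For large $i_0$, the rescaled maps converge to $P_{-i_0}$ uniformly on $|z|\le1$. If this limit were constant, the diameters of $f^{n-i_0}(B),\dots,f^n(B)$ would tend to $0$, and (\ref{eq:diam}) would again contradict (\ref{eq:max}). Thus $P_{-i_0}'(0)\ne0$ by Hurwitz's theorem, and (3) follows from (1).
\end{proof}

The points $y_j=P_j(0)$, $j\in\ZZ$, form a two-sided orbit of $f$, which we call the \emph{limiting orbit}.

\begin{proposition}\label{prop:aperiodic}
One can choose a peak sequence as in Lemma \ref{lem:limits}, and an integer $l$, such that
\[
P_l'(0)\ne0,\qquad\text{and}\qquad y_j\ne y_l\ \text{ for all }\ j\ne l .
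\]
\end{proposition}

\begin{proof}
If the sequence $(y_j)$ is not periodic, then some $y_j$ is not a periodic point of $f$, and neither is any earlier term. In this case any sufficiently negative $l$ has the required properties. It therefore suffices to replace a peak sequence with periodic limiting orbit by one whose limiting orbit is not periodic.

Suppose that $(y_j)$ is periodic, and let $\lambda$ be the Lyapunov exponent of this cycle. The cycle does not contain $0$. By Lemma \ref{lem:limits}(1) and (3), we have $|P_j'(0)|\asymp e^{\lambda j}$ for all $j\in\ZZ$. Letting $j\to\pm\infty$ in Lemma \ref{lem:limits}(2), we find that $\lambda=\chi$. Furthermore,
\begin{equation}\label{eq:comparable}
|D_{n+1}|\,r_n\longrightarrow|P_0'(0)|>0 .
\end{equation}

Choose $\eta>0$ so that $|f'(x)/f'(y_j)|$ lies between $e^{-\chi/2}$ and $e^{\chi/2}$ whenever $|x-y_j|\le\eta$. Let $x_p,\dots,x_q$ be a segment of an orbit with $|x_j-y_j|\le\eta$ for $p\le j\le q$. The mean value theorem gives
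\begin{equation}\label{eq:shadow}
|x_j-y_j|\le Ce^{-\chi(q-j)/2}\qquad(p\le j\le q).
\end{equation}
The sum of these distances is bounded independently of the segment. Consequently,
\begin{equation}\label{eq:flat}
|(f^{j-i})'(x_i)|\asymp e^{\chi(j-i)}\qquad(p\le i\le j\le q),
\end{equation}
with uniform constants.

We apply this to $x_j=c_{n+j+1}$, $j\ge-n$. For large $N$, let $[p,q]$ be the maximal interval of indices containing $0$ on which $|x_j-y_j|\le\eta$. Then $p\to-\infty$ and $q\to\infty$ as $N\to\infty$. Moreover $q$ is finite, since otherwise (\ref{eq:shadow}) would put $c_{n+1}$ on the cycle. By (\ref{eq:schwarz}), (\ref{eq:flat}) and (\ref{eq:comparable}), for $p\le j\le q$ we have
\[
a_{n+j}^2\ge c\,e^{-\chi(n+j)}|D_{n+j+1}|\ge c\,e^{-\chi n}|D_{n+1}|\ge c\,a_n^2 .
\]
If the weights $\omega_N$ are increasing, it follows that $n+q$ is a peak sequence. If they are decreasing, then $n+p$ is a peak sequence; in particular, it tends to infinity, so that $p>-n$.

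Pass to a subsequence on which the shift $q$ (resp.\ $p$) is constant modulo the period of the cycle, and apply Lemma \ref{lem:limits} to the new peak sequence. Let $(y'_j)$ be its limiting orbit, and let $(\tilde y_j)$ be the corresponding shift of $(y_j)$. Then $|y'_j-\tilde y_j|\le\eta$ for all $j\le0$ (resp.\ $j\ge0$), whereas $|y'_j-\tilde y_j|\ge\eta$ for $j=1$ (resp.\ $j=-1$). If $(y'_j)$ were periodic, the first inequality would hold for every $j$. Then (\ref{eq:shadow}) would give $y'_j=\tilde y_j$ for every $j$, contradicting the second inequality.
\end{proof}

\section{Right limits of the coefficients $\kappa_m$ and the natural boundary of $\Psi_{X,\varphi}$.}
\label{sec:main}

Fix a peak sequence $n=n_N$ and an integer $l$ as in Proposition \ref{prop:aperiodic}. They depend only on $f$. Introduce the linear functionals
\[
H_j(\varphi)=\frac{R^j}{2}\int_0^\infty\big(\varphi(P_j(-\tau))-\varphi(y_j)\big)\,\tau^{-3/2}\,d\tau\qquad(j\in\ZZ)
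\]
on $C^1(I)$.

\begin{lemma}\label{lem:H}
The functionals $H_j$ have the following properties:
\begin{list}{}{}
\item (1) $|H_j(\varphi)|\le C[\varphi]$, uniformly in $j$.
\item (2) If $\sum_{j\in\ZZ}|\alpha_j|<\infty$ and $\alpha_l\ne0$, then $\sum_j\alpha_jH_j$ is a non-zero continuous functional on $C^1(I)$.
\end{list}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:limits}(2), the difference in the integrand has absolute value at most $\min(2\|\varphi\|,Ce^{\chi j}\|\varphi'\|\tau)$. This gives (1).

To prove (2), choose a smooth compactly supported function $\psi:\RR\to[0,1]$ with $\psi(0)=1$, and put $\varphi_h(x)=h^{1/2}\psi((x-y_l)/h)$ for $h>0$. The numbers $[\varphi_h]$ are bounded.

If $j\ne l$, then $y_j\ne y_l$. For small $h$, the integrand of $H_j(\varphi_h)$ therefore vanishes on a fixed neighborhood of $\tau=0$, and $H_j(\varphi_h)=O(h^{1/2})$. For $j=l$, replacing $\tau$ by $h\tau$ and using dominated convergence, we obtain
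\[
\lim_{h\downarrow0}H_l(\varphi_h)=\frac{R^l}{2}\int_0^\infty\big(\psi(-P_l'(0)\tau)-1\big)\,\tau^{-3/2}\,d\tau<0 .
\]
By (1), we may pass to the limit term by term in $\sum_j\alpha_jH_j(\varphi_h)$. The limit is non-zero.
\end{proof}

Put $b_m=R^m\kappa_m$, so that $\sum b_mz^m=\Psi_{X,\varphi}(Rz)$.

\begin{lemma}\label{lem:right}
For fixed $X,\varphi\in C^1(I)$ we have:
\begin{list}{}{}
\item (1) $\omega_N(m)|b_m|\le CM_N$ for all $m$ and all large $N$.
\item (2) For each $j\in\ZZ$,
\[
\lim_{N\to\infty}\frac{b_{n+j}}{a_n}=-\gamma\sum_{k\ge1}\frac{X(c_k)R^{1-k}}{D_k}\,H_{j+k-1}(\varphi).
\]
\end{list}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:coeff}(1) and Proposition \ref{prop:A}(1), for $N>8/\chi$ we have
\begin{equation}\label{eq:dominate}
\omega_N(m)R^m|Q_{m,k,s}(\varphi)|\le Ce^{-\chi k/4}\,\omega_N(m)\,a_{m+k-1}\le Ce^{-\chi k/8}M_N .
\end{equation}
Since $R^m\le a_m$, claim (1) follows from Proposition \ref{prop:coeff}(2).

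To prove (2), fix $j,k,s$ and substitute $t=|D_k|r_n\tau$ in the integral $r_n^{1/2}Q_{n+j,k,s}(\varphi)$. The map $f^{k-1}$ is a local diffeomorphism at $c_1$, and $r_n\to0$. Hence
\[
f^{n+j}(c_k+s|D_k|r_n\tau)\longrightarrow P_{j+k-1}(-ss_k\tau)
\]
locally uniformly in $\tau$. By Lemma \ref{lem:dist}(3) and (\ref{eq:fixed}), the integrand is $O(\min(1,\tau))$, uniformly in $N$.

The rescaled measure gives the half-line $(\tau,\infty)$ the mass $r_n^{1/2}g_{k,s}(|D_k|r_n\tau)$. By Proposition \ref{prop:density}, this is $O(\tau^{-1/2})$ uniformly in $N$. It tends to $\gamma|D_k|^{-1}\tau^{-1/2}$ if $s=s_k$, and to $0$ otherwise. The contributions of $\tau$ near $0$ and near $\infty$ are thus uniformly small, and on the remaining range the measures converge weakly. It follows that
\[
s\,R^jr_n^{1/2}Q_{n+j,k,s}(\varphi)\longrightarrow
\begin{cases}
-\gamma D_k^{-1}R^{1-k}H_{j+k-1}(\varphi)&\text{if } s=s_k,\\
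0&\text{otherwise}.
\end{cases}
\]
Since $\omega_N(n+j)/\omega_N(n)\to1$, the bound (\ref{eq:dominate}) allows us to sum these limits over $k$ with coefficients $X(c_k)$. The error term in Proposition \ref{prop:coeff}(2) contributes $O(R^jr_n^{1/2})$, which tends to $0$.
\end{proof}

We can now prove the main result. By a natural boundary we mean a circle across no arc of which the function has a meromorphic continuation.

\begin{theorem}\label{th:main}
Let $f$ be a real analytic unimodal map as in the Introduction, satisfying (\ref{eq:H}). Let $X\in C^1(I)$.
\begin{list}{}{}
\item (1) If $X(c_k)=0$ for all $k\ge1$, then $\Psi_{X,\varphi}$ is holomorphic in the unit disc for every $\varphi\in C^1(I)$.
\item (2) Otherwise, there exist non-zero continuous linear functionals $L_1,L_2,\dots$ on $C^1(I)$ with the following property. If $L_i(\varphi)\ne0$ for every $i$, then $\Psi_{X,\varphi}$ has radius of convergence $e^{-\chi/2}$, and the circle $|z|=e^{-\chi/2}$ is its natural boundary.
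\end{list}
\end{theorem}

\begin{proof}
In case (1), the sequence $\kappa_m$ is bounded, by Proposition \ref{prop:coeff}(2).

In case (2), the function
\[
J(z)=\sum_{k\ge1}\frac{X(c_k)}{D_k}\,z^{1-k}
\]
is holomorphic for $|z|>R^2$ and is not identically zero. Hence it has only finitely many zeros on $|z|=R$.

Let $W\subset(0,2\pi)$ be an open interval with rational endpoints. Choose a non-zero function $w_0\ge0$ in $C_c^\infty(W)$, and put
\[
w(\theta)=w_0(\theta)\,\overline{J(Re^{i\theta})}\,e^{-il\theta},\qquad
\beta_j=\int w(\theta)e^{ij\theta}\,d\theta,
\]
\[
\alpha_j=\sum_{k\ge1}\beta_{j-k+1}\frac{X(c_k)R^{1-k}}{D_k}=\int w(\theta)J(Re^{i\theta})e^{ij\theta}\,d\theta .
\]
Both sequences are absolutely summable, and
\[
\alpha_l=\int w_0(\theta)\,|J(Re^{i\theta})|^2\,d\theta>0 .
\]
By Lemma \ref{lem:H}(2), $L_W=\sum_j\alpha_jH_j$ is a non-zero continuous functional.

Suppose that $\Psi_{X,\varphi}$ continues holomorphically across the arc $\{Re^{i\theta}\mid\theta\in W\}$. By Lemma \ref{lem:right}(1), Proposition \ref{prop:A}(3) applies to the sequence $(b_m)$. Dividing its conclusion by $\omega_N(n)a_n\ge cM_N$, we obtain
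\[
\sum_{j\ge-n}\beta_j\,\frac{\omega_N(n+j)}{\omega_N(n)}\,\frac{b_{n+j}}{a_n}\longrightarrow0 .
\]
By Lemma \ref{lem:right}(1), the $j$-th term is $O(|\beta_j|)$, uniformly in $N$. By Lemma \ref{lem:right}(2) and Proposition \ref{prop:A}(2), the sum therefore tends to $-\gamma L_W(\varphi)$. Thus $L_W(\varphi)=0$.

A meromorphic continuation across any arc is holomorphic across some smaller arc of the above kind. In view of Proposition \ref{prop:coeff}(3), the countably many functionals $L_W$ have the required property.
\end{proof}

\begin{corollary}\label{co:generic}
In the situation of Theorem \ref{th:main}(2), the circle $|z|=e^{-\chi/2}$ is the natural boundary of $\Psi_{X,\varphi}$ in the following cases:
\begin{list}{}{}
\item (1) For $\varphi$ in a dense $G_\delta$ subset of any Fr\'echet space which is continuously and densely embedded in $C^1(I)$. Examples are $C^p(I)$, $1\le p\le\infty$, and the space of entire functions.
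\item (2) For $\varphi(x)=e^{\xi x}$, with $\xi$ outside a countable subset of $\CC$.
\end{list}
\end{corollary}

\begin{proof}
The kernel of each $L_i$ on such a space is a proper closed subspace, so (1) follows from Baire's theorem. The function $\xi\mapsto L_i(e^{\xi x})$ is entire. It is not identically zero, because polynomials are dense in $C^1(I)$. This proves (2).
\end{proof}

Together with the theorem of Avila and Moreira quoted in the Introduction, this gives the following.

\begin{corollary}\label{co:quad}
For Lebesgue almost every non-regular parameter $a$, the map $f_a$ has the following property. Let $X$ be any non-zero real analytic function on $I$. Then, for generic smooth or entire $\varphi$, the function $\Psi_{X,\varphi}$ has a natural boundary on a circle of radius less than $1$. In particular, it has no analytic continuation to $z=1$ along any path.
\end{corollary}

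\begin{proof}
Assumption (\ref{eq:H}) holds for almost every non-regular $a$. A non-zero real analytic function on $I$ cannot vanish on the infinite set $\{c_k\}$. Now apply Corollary \ref{co:generic}.
\end{proof}

\begin{remark}
The perturbation $X$ is called \emph{horizontal} if $J(1)=0$. This is the condition satisfied by deformations within a topological conjugacy class, along which linear response has been proved under suitable hypotheses \cite{R3}, \cite{BS}. Theorem \ref{th:main}(2) applies to horizontal $X$ as well, since its proof uses only that $J$ is not identically zero. Thus, even when the response exists, it cannot in general be obtained by analytic continuation of the series (\ref{eq:Psi}).
\end{remark}

\appendix
\section{Appendix. Monotone weights and peaks of power series}

The use of nearly maximal terms to study singularities of power series is classical; see \cite{Ag}, and \cite{BrS} for the case of bounded coefficients. In Proposition \ref{prop:aperiodic} we need a version in which the weights are monotone, and we give its proof here.

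Let $(a_m)_{m\ge0}$ be a positive sequence with $\log a_m=o(m)$. If it is unbounded, put
\[
\omega_N(m)=e^{-m/N}.
\]
If it is bounded, choose positive integers $K=K_N\ge|\log a_N|$ with $K\to\infty$ and $K=o(N)$, and put
\[
\omega_N(m)=(1-e^{-m/N})^{K}.
\]
The weights are decreasing in the first case and increasing in the second. In both cases $M_N=\sup_m\omega_N(m)a_m$ is finite.

\begin{proposition}\label{prop:A}
The weights $\omega_N$ have the following properties:
\begin{list}{}{}
\item (1) $\omega_N(m)\le e^{k/N}\omega_N(m+k)$ for $m,k\ge0$.
\item (2) Suppose that $n=n_N$ satisfies $\omega_N(n)a_n\ge cM_N$ along an infinite set of $N$. Then $n\to\infty$, and there are numbers $\epsilon_N\to0$ such that
\[
|\log\omega_N(m)-\log\omega_N(n)|\le\epsilon_N|m-n|\qquad(m\ge n/2).
\]
\item (3) Let $F(z)=\sum_{m\ge0}b_mz^m$ converge for $|z|<1$, and suppose that the sequence $\omega_N(m)b_m$ is bounded for each large $N$. Suppose that $F$ continues holomorphically across an open arc $\{e^{i\theta}\mid\theta\in W\}$. Let $w\in C_c^\infty(W)$ and $\beta_j=\int w(\theta)e^{ij\theta}d\theta$. Then
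\[
\sup_{n}\Big|\sum_{m\ge0}\beta_{m-n}\,\omega_N(m)\,b_m\Big|=o(M_N)\qquad(N\to\infty).
\]
\end{list}
\end{proposition}

\begin{proof}
Claim (1) is clear in both cases.

Suppose first that $(a_m)$ is unbounded. Then $M_N\to\infty$. In (2) we have $a_n\ge cM_N$, so $n\to\infty$, and we may take $\epsilon_N=1/N$. The sum in (3) equals
\[
\int w(\theta)\,e^{-in\theta}\,F(e^{-1/N+i\theta})\,d\theta,
\]
which is bounded independently of $n$ and $N$. This proves (3).

Now suppose that $(a_m)$ is bounded. Then
\[
M_N\ge\omega_N(N)a_N\ge e^{-2K}.
\]
Since $\omega_N(n)\le(n/N)^K$ and $K\to\infty$, the hypothesis of (2) implies that $n\ge N/8$ for large $N$. The derivative of $\log\omega_N$ at $m>0$ lies between $0$ and $K/m$. Hence (2) holds with $\epsilon_N=16K/N$.

To prove (3), put $G(\zeta)=F(e^\zeta)$. This function is holomorphic and bounded on a $\delta$-neighborhood of $i\,{\rm supp}\,w$, for some $\delta>0$. For ${\rm Re}\,\zeta<0$ we have
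\[
\sum_{m\ge0}\omega_N(m)b_me^{m\zeta}=\sum_{k=0}^K(-1)^k\binom Kk G(\zeta-k/N).
\]
The right side is a finite difference of order $K$ with step $1/N$. Take $\zeta=-t+i\theta$, where $0<t<\delta/4$ and $\theta\in{\rm supp}\,w$. Once $K/N<\delta/4$, Cauchy's estimate for $G^{(K)}$ bounds this difference by
\[
CN^{-K}K!\,(2/\delta)^K\le C\Big(\frac{2K}{\delta N}\Big)^K .
\]
Multiply by $w(\theta)e^{-in\theta}$, integrate, and let $t\downarrow0$. The passage to the limit is justified because $(\beta_j)$ is absolutely summable and $\omega_N(m)b_m$ is bounded. The sum in (3) is therefore at most $C(2K/\delta N)^K$ in absolute value. This is $o(e^{-2K})$, and hence $o(M_N)$.
\end{proof}

\end{document}
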